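# The slow bond problem for the asymmetric simple exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the exclusion process on the line with right jump rate $1$ and left jump rate $q\in[0,1)$. We prove that an arbitrarily small decrease of the right rate, or increase of the left rate, at a single bond strictly reduces the maximal current. Basu, Sidoravicius and Sly proved this for $q=0$ using last passage percolation, which is not available when $q>0$.

## 1. Introduction

Particles occupy sites of $\mathbb Z+\frac12$, at most one per site. Bond $x\in\mathbb Z$ joins $x-\frac12$ and $x+\frac12$. Across each bond $x\ne0$, particles jump right at rate $1$ and left at rate $q$. Across bond $0$ these rates are $r$ and $r'$. Let $J_t$ be the net number of particles that have crossed bond $0$ by time $t$, and put $\gamma=1-q$.

The *step* initial condition has all negative sites occupied and all positive sites empty. Without a defect, it gives the maximal current $J_t/t\to\gamma/4$.

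**Theorem 1.** *Let $0\le q<1$, $0\le r\le1$, $q\le r'<\infty$ and $(r,r')\neq(1,q)$. There is a constant*
$$j=j(q,r,r')<\frac{1-q}{4}$$
*such that $J_t/t\to j$ a.s. from the step initial condition, and $\limsup J_t/t\le j$ a.s. from every initial condition.*

In particular, with $r'=q$, the critical forward rate is $r_c=1$ for every asymmetry.

**Previous results.** Janowsky and Lebowitz [JL] asked whether an arbitrarily weak slow bond changes the current of the totally asymmetric process; see also [S, CLST]. Basu, Sidoravicius and Sly [BSS] showed that it does, that is, $j(0,r,0)<1/4$ for all $r<1$. Invariant measures were studied in [BSaS], and [SSZ] showed that $1/4-j(0,r,0)$ vanishes faster than any power of $1-r$. These three papers use the last passage representation of the case $q=0$.

For $q>0$, monotonicity gives $j(q,r,r')\le j(0,r,0)$. This yields the conclusion only for $q<1-4j(0,r,0)$. To my knowledge, arbitrarily weak defects had not been treated for any fixed $q>0$. Theorem 1 treats all $q$, and its proof does not use the theorem of [BSS].

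We do not estimate the gap $\gamma/4-j$. We also do not treat defects that lower both rates, such as $(r,rq)$, which are not monotone perturbations.

**Method.** We build on the approach of Aggarwal, Corwin and Hegde [ACH2] to KPZ fixed point convergence. They replace the missing variational formula by a one-sided inequality, and show that it is asymptotically sharp for stationary initial data. They then reach other data through positive-probability events for the stationary data, together with a geometric bound on overtaking by second class particles.

We sharpen this to an exact microscopic statement. For stationary data, a bounded modification of the clocks turns the inequality into an equality at a chosen time (§3–4). These equalities chain together without loss. Hence a defect at a typical location has an effect of order at least $t^{1/3}$, and the positive-probability idea transfers this bound to step data (§5). Finally, the constant in the bound improves itself, so it can be taken arbitrarily large (§6–7).

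Averaging over the defect's location and using nearly optimal detours are ideas from [BSS]. Lemma 2 is a form of the blocking-measure comparison of [FKS, BS, DH]. The local modification is in the spirit of [AG].

## 2. Setup and cited results

### Height functions

A *height function* is a map $f:\mathbb Z\to\mathbb Z$ with increments $\pm1$. An increment $f(x+1)-f(x)=1$ represents a particle at $x+\frac12$. Two height functions are *compatible* if their difference is even. Write $f\preceq g$ if $g-f$ is nondecreasing, that is, if $g$ has a particle wherever $f$ does.

The down move $\mathsf d_x$ and the up move $\mathsf u_x$ change only the value at $x$:
$$\mathsf d_xf(x)=\max\{f(x-1),f(x+1)\}-1,\qquad \mathsf u_xf(x)=\min\{f(x-1),f(x+1)\}+1 .$$
They are attempted jumps to the right and to the left.

Each bond carries independent Poisson processes of *rings*: down rings at rate $1$, up rings at rate $q$, and *ghost* rings at rate $r'-q$. Each down ring is *marked* with probability $1-r$.

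The homogeneous flow $\Phi_{s,t}$ applies the down and up rings in $(s,t]$, ignoring marks and ghosts. The flow $\Phi^m_{s,t}$ is the same, except that at bond $m$ it skips marked rings and applies $\mathsf u_m$ at ghost rings. It is the process with the defect at $m$. The flows are well defined because, in any bounded time interval, there are ring-free bonds arbitrarily far in both directions.

We use these standard facts:

- All the flows preserve $\le$ and commute with adding constants, and $\Phi^m f\ge\Phi f$.
- Inserting one ring changes the output of a flow by at most $2$.
- $\Phi$ preserves $\preceq$.
- If $f$ is a *random walk*, meaning that its increments are i.i.d. uniform signs, and is independent of the rings in $(s,t]$, then $\Phi_{s,t}f$ is a random walk.

Let $w_y=-|\cdot-y|$ and define
$$L(y,s;x,t)=\Phi_{s,t}w_y(x),\qquad L^m(y,s;x,t)=\Phi^m_{s,t}w_y(x),\qquad D^m=L^m-L\ge0 .$$
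Both $L$ and $L^m$ are at most $-|x-y|$. Since $f\ge f(y)+w_y$, we have the one-sided variational inequality
$$\Phi_{s,t}f(x)\ge f(y)+L(y,s;x,t),\tag{1}$$
and likewise for $\Phi^m$ and $L^m$. So $L$ and $L^m$ are superadditive under concatenation.

For step data, $J_t=-\frac12L^0(0,0;0,t)$. By (1), any other initial condition has at most this current. Kingman's theorem therefore gives Theorem 1 with
$$j=\inf_{t>0}\ -\frac{\mathbb E L^0(0,0;0,t)}{2t},\tag{2}$$
apart from the inequality $j<\gamma/4$, which is what we must prove.

### Scaling

For real $N>0$ and a point $u=(y,s)$, let $u_N=(\lfloor2N^{2/3}y\rfloor,\,2Ns/\gamma)$. For $v=(x,t)$ with $t>s$, set
$$L_N(u;v)=N^{-1/3}\big(L(u_N;v_N)+N(t-s)\big).$$
For bounded, compactly supported $V\ge0$, define the gain averaged over defect locations,
$$D_N(u;v)[V]=N^{-1/3}\int V(\mu)\,D^{\lfloor 2N^{2/3}\mu\rfloor}(u_N;v_N)\,d\mu\ \ge 0.$$
For points $u=p_0,\dots,p_k=v$ with increasing times, superadditivity of $L^m$ gives
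$$D_N(u;v)[V]\ge\sum_iD_N(p_{i-1};p_i)[V]-\Big(L_N(u;v)-\sum_iL_N(p_{i-1};p_i)\Big)\int V.\tag{3}$$

### Inputs on the homogeneous process

**(A1)** As $N\to\infty$, $L_N$ converges in law to the directed landscape $\mathcal L$, locally uniformly in space and jointly over rational times [ACH1, Corollary 2.12].

Let $h_0$ be an independent random walk with $h_0(0)=0$, and let $h_t=\Phi_{0,t}h_0$. Then
$$\mathfrak h_N(x,t)=N^{-1/3}\big(h_{2Nt/\gamma}(\lfloor2N^{2/3}x\rfloor)+Nt\big)$$
converges in the same sense to $\mathfrak h(x,t)=\sup_y(B(y)+\mathcal L(y,0;x,t))$. Here $B$, the limit of $\mathfrak h_N(\cdot,0)$, is a Brownian motion of variance $2$ independent of $\mathcal L$ [ACH2, Proposition 4.1].

This convergence is joint with that of $L_N$, and holds for countably many independent copies of $h_0$. Indeed, as in [ACH2], inequality (1) bounds any subsequential limit below by $\mathfrak h$, and the two have the same law.

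**(A2)** For $t\ge1$, $\ \mathbb EL(0,0;0,t)\ge-\gamma t/2-Ct^{1/3}$.

This follows from the comparison with $q=0$ used in [ACG]. Let $J$ be the homogeneous step current at time $t$. For $q>0$, the identity of [BO] states
$$\mathbb E\prod_{i\ge0}(1+\zeta q^{J+i})^{-1}=\mathbb E\prod_{z\in Z}(1+\zeta q^z)^{-1},\qquad\zeta>0,$$
where $Z$ is a point process whose smallest point has the law of the $q=0$ current $J'$ at time $\gamma t$. Taking $\zeta=q^{-a}$ gives $\mathbb P(J\ge a)\le C\,\mathbb E[1\wedge q^{a-J'}]$. Now sum over integers $a\geq\gamma t/4$ and use $\mathbb E(J'-\gamma t/4)^+\le Ct^{1/3}$, which follows from [LR].

### Inputs on the directed landscape

**(L1)** [DOV, §10; CH]. The landscape is continuous, has independent increments in time, and obeys the max-plus composition law. Its law is invariant under translations, under $1{:}2{:}3$ scaling, and under the shears
$$\mathcal L(y,s;x,t)\mapsto\mathcal L(y+\lambda s,s;x+\lambda t,t)+2\lambda(x-y)+\lambda^2(t-s).$$
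The variable $\mathcal L(y,0;x,1)+(x-y)^2$ has the Tracy–Widom law. It is bounded by $C\log^2(2+|x|+|y|)$ for a random $C$. Spatial increments of $\mathcal L(0,0;\cdot,1)$ and $\mathcal L(\cdot,0;0,1)$ are locally absolutely continuous with respect to Brownian motion.

**(L2)** [DSV, §2 and Lemmas 3.1, 3.3]. Almost surely the following hold.

- Rightmost geodesics exist and are monotone in their endpoints. Geodesics with rational endpoints are unique.
- Geodesics on a fixed time interval with convergent endpoints have a subsequence converging uniformly to a geodesic.
- If those endpoints are rational, or the limiting geodesic is unique, then the convergent geodesics eventually coincide with their limit on each interior compact time interval.
- Geodesics with endpoints in a fixed compact set are uniformly close to their chords when their duration is small. This follows from [DOV, Corollary 10.7].

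For the last two inputs, let $\pi$ be the geodesic from $(0,0)$ to $(0,1)$.

**(L3)** [DSV, Theorem 1.3 and the discussion after it]. There is a constant $\nu<\infty$ with $\sum_{i=1}^n|\pi(\frac in)-\pi(\frac{i-1}n)|^{3/2}\to\nu$ in probability.

**(L4)** [DSV, Theorem 1.1 and the accompanying asymptotic independence theorem]. Given $[s,s+\sigma]\subset(0,1)$, let $X$ maximize $z\mapsto\mathcal L(0,0;z,s)+\mathcal L(z,s+\sigma;0,1)$. Recentre this time slab at $(X,s)$ and rescale it to unit duration. This gives a landscape $\hat{\mathcal L}$ and a path $\hat\pi$ on $[0,1]$.

As $\sigma\to0$ and $s\to s_0\in(0,1)$, the pair $(\hat{\mathcal L},\hat\pi)$ converges in law to $(\mathcal L',\Pi)$. The endpoints $(y,x)$ of $\Pi$ maximize
$$B(y)-\mathcal R(y)+\mathcal L'(y,0;x,1)-B(x)-\mathcal R(x),\tag{4}$$
where the landscape $\mathcal L'$, the two-sided Brownian motion $B$ and the two-sided Bessel-3 process $\mathcal R$ are independent. For two distinct values of $s_0$, the pairs converge jointly to independent copies.

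## 3. Localization near the maximizer

Fix $s<t$ and $x$, and write $F(f)=\Phi_{s,t}f(x)$. All estimates in this section are uniform in $s,t,x$.

**Lemma 2.** *Let $f\preceq g$ be compatible. Let $\mathcal C$ be a countable family of height functions, each of which is $\preceq f$ or $\succeq g$. Let $\mathcal G$ be generated by the $\Phi$-trajectories of $f$, $g$ and the members of $\mathcal C$, started at time $s$. Then*
$$\mathbb P\big(F(f\vee g)>F(f)\vee F(g)\,\big|\,\mathcal G\big)\le Ce^{-\kappa|F(f)-F(g)|},$$
*where $C,\kappa>0$ depend only on $q$.*

*Proof.* We may assume that $g-f$ takes both signs. A *discrepancy* is a site occupied in $g$ but not in $f$. Label it $i\in\mathbb Z+\frac12$ if $(g-f)/2$ rises there from $i-\frac12$ to $i+\frac12$. Discrepancies move under the dynamics and keep their order.

Since $f\preceq f\vee g\preceq g$, the evolution of $f\vee g$ is described by its occupation variables $\xi(i)$ at the discrepancies. Initially $\xi(i)=\mathbf 1_{i>0}$. If $F(g)-F(f)=2n$, then at time $t$
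$$F(f\vee g)-F(f)=2\#\{i<n:\xi(i)=1\},\qquad F(f\vee g)-F(g)=2\#\{i>n:\xi(i)=0\}.$$

Only rings between two adjacent discrepancies can change $\xi$. Such rings affect neither $f$, nor $g$, nor any member of $\mathcal C$, so we may draw them from an independent family of clocks. Given $\mathcal G$, the process $\xi$ is then an exclusion process on the labels with rates $1$ and $q$, whose bonds are switched on and off at prescribed times.

If $q=0$, it never moves. If $q>0$, the product measure with densities $(1+q^i)^{-1}$ is invariant for every bond. Run a copy $\xi'$ from this measure with the same clocks. With probability at least $c_q=\prod_{i>0}(1+q^i)^{-1}>0$, it starts below $\xi$, and then it stays below $\xi$. Hence, for $n\ge0$, the conditional probability that $\xi$ has a hole beyond $n$ is at most $c_q^{-1}\sum_{i>n}q^i$. The case $n\le0$ is symmetric. ∎

**Lemma 3.** *Let $f$ be a random walk and let $g:\mathbb Z\to\mathbb Z$ be deterministic. Suppose that $S=f+g$ tends to $-\infty$ in both directions a.s. Let $M=\max S$, and let $Y$ be the leftmost maximizer. Then, for an absolute constant $C$,*
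$$\mathbb P\big(\exists y:\ |y-Y|\ge d,\ S(y)\ge M-|y-Y|^{1/4}\big)\le Cd^{-1/12}.$$

*Proof.* Fix integers $a$ and $d,k\ge1$, and let $E_a=\{Y=a,\ \max_{y\ge a+d}S(y)\ge M-k\}$. Generate the $d$ increments of $f$ on $[a,a+d]$ by ordering them uniformly at random and making the first $X\sim\mathrm{Bin}(d,\frac12)$ of them positive. Condition on the ordering and on all the other increments.

Increasing $X$ by one leaves $S-S(a)$ unchanged to the left of $a$ and does not decrease it to the right. It raises it by exactly $2$ on $[a+d,\infty)$. So there is $X_0\in\{-1,\dots,d\}$ such that
$$\{Y=a\}=\{X\le X_0\},\qquad E_a\subset\{X_0-k\le X\le X_0\}.$$

Ratios of consecutive binomial probabilities give $\mathbb P(X=i)\le Cd^{-1/3}\mathbb P(X\le i)$ for $i\ge d/2-d^{2/3}$. Also $\mathbb P(X<d/2-d^{2/3})\le e^{-2d^{1/3}}$. Therefore
$$\mathbb P(E_a)\le Ckd^{-1/3}\,\mathbb P(Y=a)+e^{-2d^{1/3}}\,\mathbb P(X_0\ge0).$$

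If $X_0\ge0$, then for every value of $X$ we have $S(a)\ge M-2d$ and $S(a)>S(y)$ for all $y<a$. At most $2d+1$ integers $a$ can have both properties. Summing over $a$ gives
$$\mathbb P\big(\exists y\ge Y+d:\ S(y)\ge M-k\big)\le Ckd^{-1/3}.$$
Reflection gives the same bound on the left of the rightmost maximizer, and hence on the left of $Y$. Apply these bounds with $k=\lceil(2d)^{1/4}\rceil$ and sum over the scales $d,2d,4d,\dots$ ∎

Now let $f$ be a random walk independent of the rings after time $s$. Define
$$S(y)=f(y)+F(w_y),$$
and let $M$ and $Y$ be as above. Lemma 3 applies conditionally on the rings.

Put $f_{[a,b]}=\max_{a\le y\le b}(f(y)+w_y)$, and define $f_{\le a}$ and $f_{\ge b}$ similarly. Each agrees with $f$ on its defining interval and decreases with unit slope away from it. For $a\le y\le b$, comparison of increments gives
$$f_{\le a-1}\preceq f_{\le a}\preceq g\preceq f_{\ge b}\preceq f_{\ge b+1}\qquad\text{for } g=w_y\text{ or }g=f_{[a,b]}.\tag{5}$$

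For an integer $R\ge1$, set
$$W=f(Y)+w_Y,\qquad O=f_{\le Y-R}\vee f_{\ge Y+R},$$
so that $F(W)=M$. Call $(f,F)$ *$R$-good* if
$$F\big(O\vee(W-4)\big)=M-4,\qquad O(Y)\le f(Y)-6,\qquad F(f)=F(f_{[Y-R,Y+R]}).\tag{6}$$

**Proposition 4.** *The probability that $(f,F)$ is $R$-good tends to $1$ as $R\to\infty$, uniformly in $s,t,x$.*

*Proof. Step 1.* We show that, with probability tending to $1$ as $d\to\infty$,
$$F(f_{\le Y-d})\vee F(f_{\ge Y+d})\le M-d^{1/5}.\tag{7}$$

Let $K=\lceil d^{1/5}\rceil$ and $\alpha(y)=F(f_{\le y})$. The function $\alpha$ has increments in $\{0,2\}$ and satisfies $\alpha(y)\ge\max_{y'\le y}S(y')$. For all sufficiently negative $y$ it equals $f(y)-|x-y|$, so it tends to $-\infty$.

Let $M_y$ be the maximum of $S$ on $[y,\infty)$, and let $Y_y$ be its leftmost location. Define
$$G_y=\big\{Y_y-y\ge d,\quad M_y-K-1\le\alpha(y-1)\le M_y-K,\quad S(y)<M_y-(Y_y-y)^{1/4}\big\}.$$
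Suppose $\alpha(Y-d)>M-K$ and the exceptional event of Lemma 3 does not occur. At the first $y$ with $\alpha(y)>M-K$, the event $G_y$ holds and $\alpha(y)>\alpha(y-1)$.

On $G_y$ we have $S<M_y$ to the left of $y$, so $Y_y=Y$. For large $d$ we also have $\alpha(y-1)-S(y)\ge\frac12(Y-y)^{1/4}$ there.

Given $f$, the event $G_y$ is determined by the trajectories of $f_{\le y-1}$ and of $w_{y'}$ for $y'\ge y$. Apply Lemma 2 to $f_{\le y}=f_{\le y-1}\vee(f(y)+w_y)$, with $\mathcal C=\{w_{y'}:y'>y\}$. This gives
$$\sum_y\mathbb P\big(G_y,\ \alpha(y)>\alpha(y-1)\big)\le C\,\mathbb E\sum_{y\le Y-d}e^{-\kappa(Y-y)^{1/4}/2}=C\sum_{n\ge d}e^{-\kappa n^{1/4}/2}\to0 .$$
The same argument from the right completes the proof of (7).

*Step 2.* Let $R'=(3R)^5$, and define
$$U_z=\{F(f_{\ge z+R})>F(f_{\le z-R'}),\quad F(f_{\le z-R})>F(f_{\ge z+R'})\}.$$
At most $R'$ of these events occur. Indeed, $U_z$ and $U_{z'}$ with $z'\ge z+R'$ would give
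$$F(f_{\ge z'+R})>F(f_{\le z'-R'})\ge F(f_{\le z-R})>F(f_{\ge z+R'})\ge F(f_{\ge z'+R}).$$

Fix $z$. Let $f^-=f_{\le z-R}$ and $f^+=f_{\ge z+R}$, and let $g$ be either $f(z)+w_z-4$ or $f_{[z-R,z+R]}$. Consider the four pairs $(f^-,g)$ and $(f^-\vee g,f^+)$. Call $z$ *bad* if $U_z$ occurs and one of these pairs $(g_1,g_2)$ satisfies
$$|F(g_1)-F(g_2)|\ge R^{1/5}-4,\qquad F(g_1\vee g_2)>F(g_1)\vee F(g_2).$$
By (5), each pair is ordered by $\preceq$, and the four functions defining $U_z$ may be included in $\mathcal C$. Lemma 2 gives
$$\sum_z\mathbb P(z\text{ is bad})\le 4Ce^{-\kappa(R^{1/5}-4)}\sum_z\mathbb P(U_z)\le 4CR'e^{-\kappa(R^{1/5}-4)}\to0 .$$

Suppose that no $z$ is bad and that (7) holds for $d=R$ and $d=R'$. Take $z=Y$. Since $f^\pm\ge W-2R$, we have $F(f^\pm)\ge M-2R$, so $U_Y$ occurs. Also $F(g)\ge M-4$ and $F(f^\pm)\le M-R^{1/5}$. It follows that $F(f^-\vee g)=F(g)$, and then that $F(f^-\vee g\vee f^+)=F(g)$.

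The two choices of $g$ give the two equalities in (6). Finally, $f^\pm(Y)\ge f(Y)-4$ would imply $F(f^\pm)\ge M-4$, which is false for large $R$. By parity, $O(Y)\le f(Y)-6$. ∎

## 4. Switches

Let $h_s=\Phi_{0,s}h_0$, where $h_0$ is a random walk. Fix a terminal point $(x,T)$, and put $F_s(f)=\Phi_{s,T}f(x)$. Let $Y_s$ be the maximizer associated with $(h_s,F_s)$. Call the time $s$ *$R$-good* if this pair is $R$-good.

A height function $g$ is *sufficient at time $s$* if it is compatible with $h_s$, satisfies $g\le h_s$, and has $F_s(g)=h_T(x)$. The flow $\Phi$ takes sufficient functions to sufficient functions.

Fix $R$ and $\rho\in(0,1)$. For integers $z$ and $1\le s<T$, the *box* of $(z,s)$ is $[z-R,z+R]\times(s-\rho,s]$. Call $(z,s)$ a *candidate* if $s$ is $R$-good, $Y_s=z$, and the box contains no rings.

The last condition is cheap:
$$\mathbb P\big(\text{the box of }(Y_s,s)\text{ contains a ring}\big)\le2(1+r')(2R+1)\rho.\tag{8}$$
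To see this, note that one extra ring takes the random walk law of the increments to a law with density at most $2$. The later dynamics preserves this bound. So inserting a ring before time $s$ at most doubles $\mathbb P(Y_s=z)$. Apply the Mecke formula for Poisson processes and sum over $z$.

### The inserted word

Suppose $g'\le g$ are compatible and differ on a finite set. Then some word of down moves on that set takes $g$ to $g'$. Indeed, a highest point of $g$ in the set where they differ is a local maximum and can be lowered. By monotonicity, this word takes every function below $g$ to a function below $g'$.

Let $(z,s)$ be a candidate. Put $f=h_s$ and $F=F_s$, and take $M,W,O$ from §3. Define
$$P_k=O\vee(W-2k),\qquad k=0,1,2.$$
These functions lie below $f$ and agree with it outside $(z-R,z+R)$. By (6), $P_k$ has a local maximum of height $f(z)-2k$ at $z$. Since $W-2\le P_1\le P_2+2$,
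$$F(P_1)=M-2,\qquad F(P_2)=M-4.\tag{9}$$

Choose words of down moves as above:
$$\omega_0: f\to P_0,\qquad\omega_1:\mathsf d_zP_0\to P_1,\qquad\omega_2:\mathsf d_zP_1\to P_2 .$$
They can be chosen to depend only on the increments of $f$ on $[z-R,z+R]$, and their lengths are bounded in terms of $R$. None of them uses $z$.

Moreover, $\omega_{k+1}$ fixes $P_k$ for $k=0,1$. It acts only at points $y\ne z$ where $P_k(y)=W(y)-2k$, and at such a point the neighbour towards $z$ is higher.

The *word of the candidate* is, in chronological order,
$$\omega_0,\quad\omega_1,\quad\mathsf d_z^*,\quad\omega_1,\quad\omega_2 .$$
Here $\mathsf d_z^*$ is a marked down ring if $r<1$. If $r=1$, it is a down ring followed by a ghost ring at $z$.

Call $(z,s)$ a *switch* if emptying its box would make it a candidate, and the box contains exactly that candidate's word.

**Lemma 5.** *If $(z,s)$ is a switch, then:*

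1. *$h_s(z)+w_z$ is sufficient at time $s$.*
2. *Every $g$ that is sufficient at time $s-\rho$ satisfies $\Phi^z_{s-\rho,s}\,g(z)\ge h_s(z)+2$.*
3. *There are at most $R$ switches at time $s$.*

*Proof.* Let $f,M,P_k$ refer to the configuration with the box emptied. The bonds $z\pm R$ do not ring during $(s-\rho,s]$, so the word commutes with the other rings in this interval. Apply those other rings first. They take $h_{s-\rho}$ to $f$. The word then acts as
$$f\to P_0\to P_0\to\mathsf d_zP_0\to P_1\to P_1 .$$
Thus $h_s=P_1$ and $h_T(x)=M-2=F(W-2)$. This proves part 1.

Let $g$ be sufficient at time $s-\rho$, and suppose that $g(z)<f(z)$. Under $\Phi$, it lies below $\mathsf d_zP_0$ after $\omega_0$. It then lies below $P_1$ after the first $\omega_1$, below $\mathsf d_zP_1$ after $\mathsf d_z^*$, and below $P_2$ at the end. By (9), this contradicts sufficiency.

So $g(z)=f(z)=h_s(z)+2$. Under $\Phi^z$ the value at $z$ does not end up lower, since the down ring is either skipped or followed by $\mathsf u_z$. This proves part 2.

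If $(z',s)$ is also a switch, part 1 and (9) show that $h_s(z')+w_{z'}$ does not lie below $P_2$. Hence $P_1(z')>P_2(z')$, so $|z'-z|<R$. This proves part 3. ∎

There is $b=b(q,r,r',R,\rho)>0$ such that a box contains exactly any given one of these words with probability at least $b$. Let $\psi\in[0,1]$ be a function of the initial data and the rings that changes by at most $\epsilon$ when such a word is inserted. Conditioning on everything outside the box gives
$$\mathbb E[\psi;\ (z,s)\text{ is a switch}]\ge b\,\mathbb E[\psi-\epsilon;\ (z,s)\text{ is a candidate}].\tag{10}$$

The next lemma shows that the gains from switches add up, with no error per switch.

**Lemma 6.** *Let $s_1<s_2$ be $\tilde R$-good times, where $\tilde R$ need not equal $R$. Let $n_m$ be the number of switches $(m,s)$ with $s_1+1\le s\le s_2$. Then, for every $m$,*
$$D^m(Y_{s_1},s_1;Y_{s_2},s_2)\ge2n_m-4\tilde R .$$

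*Proof.* Write $Y_i=Y_{s_i}$. By (6), $g_0=(h_{s_1})_{[Y_1-\tilde R,Y_1+\tilde R]}$ is sufficient at time $s_1$. Also $g_0\le h_{s_1}(Y_1)+w_{Y_1}+2\tilde R$.

We claim that, after $n$ switches on bond $m$, the $\Phi^m$-evolution of $g_0$ dominates a sufficient function plus $2n$. Between switches this persists because $\Phi^m\ge\Phi$. At the next switch $(m,s)$, part 2 of Lemma 5 shows that its value at $m$ is at least $h_s(m)+2n+2$. So it dominates $h_s(m)+w_m+2(n+1)$, and part 1 completes the induction.

Hence $\Phi^m_{s_1,s_2}g_0\ge g+2n_m$ for some $g$ that is sufficient at time $s_2$. Let $O$ be as in (6), at time $s_2$ and with radius $\tilde R$. Since $F_{s_2}(O)<h_T(x)$, there is $y$ with $g(y)>O(y)$. Necessarily $|y-Y_2|<\tilde R$, and there $O(y)\ge h_{s_2}(Y_2)-2\tilde R+|y-Y_2|$. So $g(Y_2)\ge h_{s_2}(Y_2)-2\tilde R$. Combining these bounds,
$$L^m(Y_1,s_1;Y_2,s_2)\ge h_{s_2}(Y_2)-h_{s_1}(Y_1)+2n_m-4\tilde R .$$
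By (1), the height difference on the right is at least $L(Y_1,s_1;Y_2,s_2)$. ∎

## 5. A gain of order $t^{1/3}$ for step data

**Lemma 7.** *The variables $(Y_s-x)/(T-s)^{2/3}$ are tight as $T-s\to\infty$.*

*Proof.* By stationarity, take $s=x=0$ and $T=2N/\gamma$. Suppose $Y_0\ge2N^{2/3}A$. The wedges $w_y$ are ordered by $\preceq$, and $\Phi$ preserves this order. Together with (1) and the maximality of $Y_0$, this gives
$$\mathfrak h_N(1,1)-L_N(0,0;0,1)\ge L_N(A,0;1,1)-L_N(A,0;0,1).$$
The left side is tight. The right side converges to $2A-1$ plus a difference of two Tracy–Widom variables. So the event has small limiting probability when $A$ is large. The other tail is symmetric. ∎

For a rectangle $Q\subset\mathbb R^2$ and $k\in\mathbb N$, put
$$G_N(Q,k)=1\wedge\inf_{(y,x)\in Q}D_N(y,0;x,1)[\mathbf 1_{[-k,k]}].$$

**Proposition 8.** *For every $A\in\mathbb N$ and $\delta>0$ there is $k$ such that, for all large real $N$,*
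$$\mathbb P\big(G_N([-A,A]^2,k)\ge1/k\big)\ge1-\delta .$$

*Proof.* Since $G_N$ increases with $k$, it suffices to prove the following: every sequence $N\to\infty$ has a subsequence along which the variables $G_N([-A,A]^2,k)$ converge jointly in law, and a.s. one of the limits is positive.

Take independent random walks $h^{(i)}_0$, $i\in\mathbb N$, driven by the same rings. A *probe* is a pair $(i,x)$ with $x$ rational. It refers to the construction of §4 for $h^{(i)}$ and the terminal point $(x,1)_N$, so $T=2N/\gamma$.

For a probe, let $p_1,p_2$ be the rescaled points $(Y_s,s)$ at $s=T/3$ and $s=2T/3$. For a probe and parameters $k,R\in\mathbb N$ and rational $\rho$, let
$$Z_N=N^{-1}\#\big\{\text{switches }(z,s):\ |z|\le2N^{2/3}(k-1),\ \ T/3+1\le s\le2T/3\big\}.$$
By Lemma 5, $Z_N$ is bounded uniformly in $N$.

Pass to a subsequence along which all these variables converge jointly in law, together with those in (A1) and all $G_N(Q,k)$ with $Q$ rational. Denote the limits of $Z_N$ and $G_N$ by $Z$ and $G$. Let $\mathcal H$ be generated by $\mathcal L$, the Brownian motions $B_i$, and the variables $G(Q,k)$.

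By Lemma 7, the limits of $p_1$ and $p_2$ maximize $\mathfrak h^{(i)}(\cdot,s)+\mathcal L(\cdot,s;x,1)$ at $s=\frac13$ and $s=\frac23$. These maximizers are a.s. unique, since the first summand has Brownian increments independent of the second. So they are $\mathcal H$-measurable.

*Step 1: for each probe, a.s. some $(k,R,\rho)$ has $\bar Z:=\mathbb E[1\wedge Z\mid\mathcal H]>0$.*

Fix $\delta'>0$. By Proposition 4, (8) and Lemma 7, we can choose $(k,R,\rho)$ so that, for large $N$, each time counted in $Z_N$ has a candidate in the counted region with probability at least $1-\delta'$.

Let $\psi\in[0,1]$ be a Lipschitz function of finitely many of the coordinates generating $\mathcal H$. Its prelimiting version changes by $O(N^{-1/3})$ when a word is inserted. Summing (10) over $(z,s)$ and passing to the limit gives
$$\mathbb E[\psi Z]\ge\frac{2b}{3\gamma}\,(\mathbb E\psi-\delta').$$
By approximation in $L^1$, this holds for all $\mathcal H$-measurable $\psi\in[0,1]$. Taking $\psi=\mathbf 1_{\bar Z=0}$ gives $\mathbb P(\bar Z=0)\le\delta'$. Since $\delta'$ is arbitrary, Step 1 follows.

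*Step 2: a lower bound for $G$.*

Apply Lemma 6 with $\tilde R=\lceil\log N\rceil$. By Proposition 4, with probability tending to $1$,
$$D_N(p_1;p_2)[\mathbf 1_{[-k,k]}]\ge Z_N-o(1).$$
Define the continuous function
$$\Delta(y,x')=\mathcal L(y,0;x',1)-\mathcal L(y,0;p_1)-\mathcal L(p_1;p_2)-\mathcal L(p_2;x',1)\ge0 .$$
Use (3), pass to the limit, and condition on $\mathcal H$. Almost surely, for all probes, parameters and rational $Q$,
$$G(Q,k)\ge\bar Z-2k\sup_Q\Delta.\tag{11}$$

*Step 3: a.s. every $(y,x')\in\mathbb R^2$ has a probe with $\Delta(y,x')=0$.*

By (L2), some geodesic from $(y,0)$ to $(x',1)$ agrees on $[\frac13,\frac23]$ with the geodesic between rational points $(y_0,0)$ and $(x,1)$. Again by (L2), the same is true of every geodesic to $(x,1)$ that starts in a small rational interval around $y_0$.

Given $\mathcal L$, there is positive probability that all maximizers of $B_i+\mathcal L(\cdot,0;x,1)$ lie in any specified open interval. This follows from the full support of Brownian motion and the parabolic decay in (L1). By independence, a.s. for every rational interval and rational $x$, some $i$ has this property. The corresponding probe has $\Delta(y,x')=0$.

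By Steps 1–3, every point of $[-A,A]^2$ lies in the interior of a rational rectangle $Q$ with $G(Q,k)>0$ for some $k$. A finite subcover gives $G([-A,A]^2,k)>0$ for some $k$. ∎

## 6. Detours in the directed landscape

A *broken geodesic* $\Gamma$ from $u$ to $v$ is a concatenation of finitely many geodesics, all of whose end times are rational. Its *deficit* $\Delta(\Gamma)$ is $\mathcal L(u;v)$ minus the sum of their weights.

Let $\pi$ be a geodesic on $[s,s+\sigma]$. An *$(A,\eta,\theta)$-detour* of $\pi$ is a broken geodesic $\Gamma$ with the same endpoints and one junction, at time $s+\sigma/2$, such that
$$\sup|\Gamma-\pi(s)|,\ \sup|\pi-\pi(s)|<A\sigma^{2/3},\qquad\int(\Gamma-\pi)>\eta\sigma^{5/3},\qquad\Delta(\Gamma)<\theta\sigma^{1/3}.$$

**Lemma 9.** *There are $A,\eta>0$ such that for every $\theta>0$ there is $p>0$ with the following property. Fix rational points $u,v$, and cut the geodesic between them into $n$ pieces of equal duration. With probability tending to $1$ as $n\to\infty$, at least $pn$ of the pieces have an $(A,\eta,\theta)$-detour.*

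*Proof.* A shear preserves areas and deficits. It changes displacements within a piece by $O(\sigma)=o(\sigma^{2/3})$. So, at the cost of increasing $A$ by one, we may take $u=(0,0)$ and $v=(0,1)$.

*Step 1: detours have positive probability.* Let
$$S(z)=\mathcal L(0,0;z,\tfrac12)+\mathcal L(z,\tfrac12;0,1).$$
This function decays quadratically. It is locally Brownian, so it is not concave. Hence there is a random $\lambda_0$ for which $S(z)+4\lambda_0z$ has more than one maximizer. Let $z_-<z_+$ be the extreme ones.

Let $\Gamma_z$ be the concatenation of the rightmost geodesics through $(z,\frac12)$. It is nondecreasing in $z$, so $\eta_0=\int(\Gamma_{z_+}-\Gamma_{z_-})>0$.

For fixed $\lambda$, shear the two independent halves of the landscape in opposite directions, so that a path $\Gamma(t)$ becomes $\Gamma(t)-\lambda\min(t,1-t)$. Gluing the halves by the composition law gives a landscape $\mathcal L^\lambda$ with the same law as $\mathcal L$. The image of $\Gamma_z$ has weight $S(z)+4\lambda z$, up to a constant independent of $z$.

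As $\lambda\uparrow\lambda_0$, the maximizers of $S(z)+4\lambda z$ are at most $z_-$ and converge to $z_-$. Take $z'>z_+$ close to $z_+$, with $z'-\lambda/2$ rational. For $\lambda$ close enough to $\lambda_0$, the image of $\Gamma_{z'}$ has deficit less than $\theta$ in $\mathcal L^\lambda$. The area between it and a geodesic is at least $\eta_0$. Both paths are bounded by a random $A_0$ that does not depend on $\theta$.

Choose constants $A,\eta$ with $\mathbb P(A_0<A,\ \eta_0>\eta)>0$. On this event, for each $\theta$, a set of $\lambda$ of positive Lebesgue measure yields a detour in $\mathcal L^\lambda$. By Fubini's theorem, for every $\theta$, the geodesic from $(0,0)$ to $(0,1)$ has an $(A,\eta,\theta)$-detour with rational junction with positive probability.

By (L2), the strict inequalities persist when the endpoints move slightly. So there are $\epsilon>0$ and a Borel set $\mathcal S$ of landscapes, of positive probability, on which every geodesic from $(y,0)$ to $(x,1)$ with $|y|,|x|<\epsilon$ has such a detour. Decreasing $\epsilon$, we may assume that it is not an atom of $|\Pi(0)|$ or $|\Pi(1)|$.

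*Step 2: a law of large numbers.* In the notation of (L4) for the $i$th piece, let
$$\chi_i=\mathbf 1\{\hat{\mathcal L}\in\mathcal S,\ |\hat\pi(0)|<\epsilon,\ |\hat\pi(1)|<\epsilon\},$$
and set $\chi_1=\chi_n=0$. The centre $X$ is independent of the slab, so $\hat{\mathcal L}$ has exactly the law of a landscape. We may therefore approximate $\mathbf 1_{\mathcal S}$ in $L^1$ by continuous functions, uniformly in $i$ and $n$. By (L4) and a second moment computation,
$$\frac1n\sum_i\chi_i\to2p:=\mathbb P\big(\mathcal L'\in\mathcal S,\ |\Pi(0)|<\epsilon,\ |\Pi(1)|<\epsilon\big)\quad\text{in }L^2 .$$

It remains to check that $p>0$. Given $B$ and $\mathcal L'$, there is a finite $C$ with
$$B(y)-B(x)+\mathcal L'(y,0;x,1)\le C\log^2(2+|x|+|y|).$$
With positive probability, the independent process $\mathcal R$ exceeds any prescribed multiple of $\log^2(2+|\cdot|)$ outside $(-\epsilon,\epsilon)$. This forces the maximizer of (4) into $(-\epsilon,\epsilon)^2$. ∎

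## 7. Self-improvement and the proof of Theorem 1

By the Skorokhod representation, realize a copy of the rings for each $N\in\mathbb N$ so that $L_N\to\mathcal L$ a.s., locally uniformly in space at all rational times.

Say that **$\mathrm P(c)$ holds** if the following is true. For all rational points $u,v$ at nonnegative times with time difference $\tau>0$, and every bounded rational open interval $I$,
$$\big(c\tau-D_N(u;v)[\mathbf 1_I]\big)^+\,\mathbf 1\{\pi\subset I\}\to0\quad\text{in probability}.\tag{12}$$
Here $\pi$ is the geodesic from $u$ to $v$, and $\pi\subset I$ means that its range lies in $I$.

In the next two proofs, we cut $\pi$ into $n$ pieces of duration $\sigma=\tau/n$, at times $t_0<\dots<t_n$.

**Proposition 10.** *$\mathrm P(c)$ holds for some $c>0$.*

*Proof.* Let $a_i=\lfloor\sigma^{-2/3}\pi(t_i)\rfloor$, and fix an integer $K>\nu+2$. By (L3), scaling and shearing,
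$$\sum_i|a_i-a_{i-1}|\le Kn$$
with probability tending to $1$ as $n\to\infty$. The value $a_0$ is deterministic, so there are at most $2^{(K+2)n}$ such sequences. In each, at least $n/2$ increments have size at most $2K$.

Apply Proposition 8 with $A=2K+2$ and $\delta=2^{-4(K+4)}$, obtaining $k$. This $k$ does not depend on $u,v,I$. Call $(i,a)$ *open* if
$$D_N(y,t_{i-1};x,t_i)\big[\mathbf 1_{\sigma^{2/3}[a-k-1,\,a+k+1]}\big]\ge\sigma/k$$
for all $y,x$ within $(2K+1)\sigma^{2/3}$ of $a\sigma^{2/3}$.

By Proposition 8 at scale $\sigma N$, each pair is open with probability at least $1-\delta$ for large $N$. These events are independent for different $i$. So the probability that some admissible sequence has at least $n/4$ closed pairs $(i,a_{i-1})$ is at most $2^{(K+3)n}\delta^{n/4}=2^{-n}$.

Outside these exceptional events, at least $n/4$ pieces of $\pi$ have an open pair and an increment of size at most $2K$. On $\{\pi\subset I\}$, their windows lie in $I$ when $n$ is large. Apply (3) along $\pi$, where the error term tends to zero. This gives
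$$D_N(u;v)[\mathbf 1_I]\ge\tau/(4k)-o(1).$$
Let $N\to\infty$ and then $n\to\infty$. ∎

**Proposition 11.** *If $c>0$ and $\mathrm P(c)$ holds, then $\mathrm P(c')$ holds for some $c'>c$.*

*Proof.* Take $A,\eta$ from Lemma 9. Put $A_1=A+1$ and $\theta=c\eta/(4A_1^2)$, take the corresponding $p$, and set
$$c'=c\Big(1+\frac{p\eta}{4A_1}\Big).$$

Any subsequence has a further subsequence along which (12) holds a.s. for all rational $u,v,I$. It suffices to prove (12) for $c'$ along this further subsequence. Write $\mathcal D=\liminf D_N$ along it. Then $\mathcal D$ is nonnegative, is monotone and superadditive in $V$, and satisfies (3) with $\mathcal L$ in place of $L_N$.

We first claim that, for every broken geodesic $\Gamma$ from $u$ to $v$,
$$\mathcal D(u;v)[V]\ge c\int V(\Gamma(t))\,dt-\Delta(\Gamma)\int V,\tag{13}$$
provided that $V$ is continuous near the range of $\Gamma$.

By (3), it suffices to treat a geodesic. Take a fine rational partition of its time interval. Move the interior partition points slightly, to rational positions. By continuity of $\mathcal L$, the resulting error in (3) is as small as we like.

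Discard the first and last pieces, whose gains are nonnegative. By (L2), each remaining geodesic lies in a short rational interval $I'$ close to the corresponding value of $\Gamma$. Apply $\mathrm P(c)$ to it, using $V\ge(\inf_{I'}V)\mathbf 1_{I'}$. The resulting Riemann sums converge to the integral in (13), which proves the claim.

Now fix rational $u,v,I$ and work on $\{\pi\subset I\}$. Put $p_i=(\pi(t_i),t_i)$. By (13), every piece satisfies $\mathcal D(p_{i-1};p_i)[\mathbf 1_I]\ge c\sigma$.

Suppose the $i$th piece has a detour $\Gamma$. Let $V$ rise linearly from $0$ to $1$ across the interval of radius $A_1\sigma^{2/3}$ around $\pi(t_{i-1})$, and vanish elsewhere. Then $\int V=A_1\sigma^{2/3}$, and $V\le\mathbf 1_I$ for large $n$. Apply (13) to $\Gamma$ with $V$, and to $\pi$ with $\mathbf 1_I-V$. Adding the results,
$$\mathcal D(p_{i-1};p_i)[\mathbf 1_I]\ \ge\ c\sigma+\frac{c\int(\Gamma-\pi)}{2A_1\sigma^{2/3}}-\theta A_1\sigma\ \ge\ c\sigma\Big(1+\frac{\eta}{4A_1}\Big).$$

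By Lemma 9, at least $pn$ pieces have detours with probability tending to $1$. Summing over the pieces and letting $n\to\infty$ gives $\mathcal D(u;v)[\mathbf 1_I]\ge c'\tau$ a.s. on $\{\pi\subset I\}$. ∎

*Proof of Theorem 1.* The set of $c\ge0$ for which $\mathrm P(c)$ holds is a closed interval. By Propositions 10 and 11, it is $[0,\infty)$.

Take $u=(0,1)$ and $v=(0,2)$, and choose $I$ with $\mathbb P(\pi\subset I)\ge\frac12$. On this event, $D_N(u;v)[\mathbf 1_I]\to\infty$ in probability. Let $T=6N/\gamma$, write $m=m(\mu)=\lfloor2N^{2/3}\mu\rfloor$, and define
$$X_N=N^{-1/3}\int_ID^{m}(m,0;m,T)\,d\mu\ \ge0 .$$
Superadditivity of $L^m$, together with $L^m\ge L$, gives
$$X_N\ge D_N(u;v)[\mathbf 1_I]-\int_I\big(L_N(\mu,0;\mu,3)-L_N(\mu,0;u)-L_N(u;v)-L_N(v;\mu,3)\big)\,d\mu .$$
The last integral converges a.s. to a finite limit. Hence $\mathbb EX_N\to\infty$.

By translation invariance, $\mathbb EX_N=|I|\,N^{-1/3}\,\mathbb ED^0(0,0;0,T)$. So $T^{-1/3}\,\mathbb ED^0(0,0;0,T)\to\infty$. By (A2), for large $N$,
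$$\mathbb EL^0(0,0;0,T)\ \ge\ -\frac{\gamma T}2-CT^{1/3}+\mathbb ED^0(0,0;0,T)\ >\ -\frac{\gamma T}2 .$$
By (2), $j<\gamma/4$. ∎
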